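\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hf}{\mathcal{H}_{\mathrm f}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\res}{res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Nonlinear horocycle invariant measures]{Horocycle dynamics: nonlinear invariant measures and surfaces of Veech type}
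\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the horocycle flow on strata of translation surfaces has ergodic invariant probability measures which are not linear in period coordinates. They live on bundles of spheres over Teichm\"uller curves, and they occur in genus seven. We then classify, in every stratum, the ergodic measures for which each minimal component of the horizontal foliation comes from a lattice surface. Any configuration of horizontal saddle connections and any number of components is allowed. We also prove that the corresponding orbits equidistribute. The main step is a rigidity theorem for horocycle invariant horizontal displacements of an arbitrary $\SL_2(\R)$-invariant measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The group $G=\SL_2(\R)$ acts on each stratum of translation surfaces, and many questions about flat geometry and rational billiards reduce to questions about this action; see \cite{MT}. The subgroup $U$ of upper triangular unipotent matrices gives the horocycle flow. On a homogeneous space, Ratner \cite{R1} proved that every ergodic measure of a unipotent flow is homogeneous. One would like a similar theorem on strata, with the linear structure of period coordinates in place of the group structure.

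For the full upper triangular group there is such a theorem. Eskin and Mirzakhani \cite{EM} proved that its ergodic measures are $G$-invariant and affine. Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} extended this to products of strata.

For $U$, the ergodic measures have been classified on minimal sets \cite{SW}, on spaces of branched covers of lattice surfaces \cite{EMaM}, and on the eigenform loci in $\HH(1,1)$ by Calta and Wortman \cite{CW} and by Bainbridge, Smillie and Weiss \cite{BSW}. Chaika, Smillie and Weiss \cite{CSW} showed that the analogues of Ratner's orbit closure and genericity theorems are false. Recently Solan \cite{So} announced that an ergodic measure which is not $G$-invariant either diverges under the backward geodesic flow or converges to the affine measure of a smaller locus. That announcement relies on work in preparation, and it does not identify the measures of these two kinds.

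Call a measure on a stratum of area one surfaces \emph{linear} if it is a countable sum of measures, each of which is absolutely continuous, in some period chart, with respect to volume on the area one locus of a real affine subspace. (When horizontal saddle connections cut the surfaces into several pieces, one should allow the area of each piece to be fixed. This does not affect the next theorem.) As far as we know, all the ergodic measures in the literature are linear. The most direct analogue of Ratner's measure classification would say that this is always so. Our first result is that it is not.

\begin{thm}\label{thm: nonlinear}
Let $m\in\{1,2,4,8,\dots\}$. The stratum $\HH(4m-1,4m-1,4m-1,4m-1)$, of genus $8m-1$, carries $U$-invariant ergodic probability measures which are singular with respect to every linear measure, and for which almost every surface has no horizontal saddle connection.

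More precisely, relative cohomology contains a direct sum $P\oplus F_1\oplus\dots\oplus F_m$ of a plane and $m$ Euclidean spaces of dimension four with the following property. For any $r_1,\dots,r_m>0$ there is such a measure which is a countable sum of measures, each absolutely continuous, in a suitable period chart, with respect to volume on
\begin{equation}\label{eq: quadric}
Q=\big\{(x+v_1+\dots+v_m,\ y):\ x,y\in P,\ \area(x,y)=1,\ v_i\in F_i,\ |v_i|=r_i\big\}.
\end{equation}
\end{thm}

For $m=1$ this is a six dimensional measure in $\HH(3,3,3,3)$, carried by a bundle of $3$-spheres over a closed $G$-orbit. Through the conjugacy of Calderon and Farre \cite{CF} it also gives an ergodic measure for the earthquake flow in genus seven.

The construction starts from Calta's observation \cite{Ca} that adding a real Rel class to $dx$ commutes with $U$. The same is true of any cohomology class which is parallel along the horocycle. Most such classes do not stay bounded, but those in the Forni subspace \cite{AEM} do. When the monodromy on that subspace is infinite, the class fills out an orbit of a compact Lie group. The surfaces we use are square-tiled cyclic covers \cite{FMZ}, and the unitary monodromy of cyclic covers is well known \cite{Mc}.

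\subsection{Measures of Veech type}
Our second result says that over closed $G$-orbits there are no further mechanisms of this kind. The horizontal saddle connections cut a surface $M$ into cylinders and minimal components. A \emph{model} of a minimal component $N$ is a closed translation surface $Y$ whose horizontal foliation is that of $N$ with each boundary circle collapsed to a point. We say that $M$ is of \emph{Veech type} if every minimal component has a model which is a lattice surface. A measure is of Veech type if almost every surface is. Of the seven types of measures in \cite[Theorem 1.1]{BSW}, all but the flat measure are of Veech type. So are the measures in Theorem \ref{thm: nonlinear}.

After a normalization, the lattice model is unique. The component $N$ is then determined by $Y$ and a cohomology class, the \emph{displacement}, which is the difference between the horizontal periods of $N$ and $Y$. The displacements form a flat vector bundle over the orbit $C=\tG/\Gamma$ of $Y$, where $\tG$ is the universal cover of $G$. We call a displacement \emph{bounded} if its $\Gamma$-orbit is bounded. The closure of the image of $\Gamma$ acting on the bounded displacements is a compact group $K$. The simplest bounded displacements are the \emph{sliding classes}, which move the endpoints of horizontal separatrices. They include real Rel and the surgeries which split a singularity or open a slit. Precise definitions are in \S\ref{sec: strata}--\S\ref{sec: construction}.

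\begin{thm}\label{thm: classification}
Let $\mu$ be a $U$-invariant ergodic probability measure of Veech type on any stratum, with $k$ minimal components and $l$ cylinders. There are closed orbits $C_i=\tG/\Gamma_i$ and bounded displacements $b_i$ such that $\mu$ is the image of an ergodic homogeneous measure on
\[
X=\T^l\times\prod_{i=1}^k(\tG\times K_i)/\Gamma_i
\]
under the $U$-equivariant map $\Psi$ of \S\ref{subsec: bounded}, which builds a surface from its twists, models and displacements. Moreover:
\begin{enumerate}
\item The model of the $i$-th component is distributed according to Haar measure on $C_i$. Given the model, the displacement is uniformly distributed on the orbit $K_ib_i$.
\item Almost surely, every boundary circle of a minimal component has zero holonomy.
\item If the Forni subspace of $C_i$ vanishes, as it does in genus one and two, then $b_i$ is a sliding class.
\end{enumerate}
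\end{thm}

Recall that $M$ is \emph{generic} for $\mu$ if $\frac1T\int_0^Tf(u_sM)\,ds\to\int f\,d\mu$ for every compactly supported continuous $f$. The next statement is a converse to Theorem \ref{thm: classification}.

\begin{thm}\label{thm: generic}
Let $M$ be a surface of Veech type whose displacements are all bounded. Then $M$ is generic for one of the measures of Theorem \ref{thm: classification}, and lies in its support.
\end{thm}

The main step in the classification does not require a closed orbit. The displacement bundle $D$ is defined over the whole stratum $\Hf$ of framed surfaces, and $\tG$ acts on it.

\begin{thm}\label{thm: rigidity}
Let $\nu$ be a $\tG$-invariant ergodic probability measure on $\Hf$, and let $\theta$ be a $U$-invariant probability measure on $D$ which projects to $\nu$. Then $\theta$ is $\tG$-invariant, and it is carried by a measurable $\tG$-invariant subbundle with a $\tG$-invariant Euclidean metric.
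\end{thm}

Closely related questions about oscillations of the Kontsevich--Zorich cocycle are studied by Al-Saqban and Forni \cite{AF} and by Chaika and Khalil \cite{CK}. Our proof borrows two classical ideas. The finite dimensionality of spaces of invariant sections comes from proofs of superrigidity (see \cite{Zi}). Rescaling at a point of approximate continuity comes from Sullivan's rigidity argument \cite{Su}.

We do not classify all $U$-ergodic measures. When a minimal component is modeled only on a locus of higher dimension, we have no canonical choice of model, and no substitute for Dani's theorem to identify its distribution. Theorem \ref{thm: nonlinear} shows that a general classification must allow compact groups of positive dimension.

\subsection{Guide to the paper}
In \S\ref{sec: strata} we define the displacement bundle. In \S\ref{sec: models} we show that twists, models and displacements are coordinates on the set of surfaces of Veech type. In \S\ref{sec: construction} we construct invariant measures and prove Theorem \ref{thm: nonlinear}. In \S\ref{sec: sections} we study $U$-invariant sections of vector bundles. In \S\ref{sec: classification} we prove Theorems \ref{thm: rigidity} and \ref{thm: classification}, and in \S\ref{sec: generic} we prove Theorem \ref{thm: generic}.

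\section{Strata and framed surfaces}\label{sec: strata}

\subsection{Translation surfaces}
A translation surface $Y$ comes with a finite nonempty set $\Sigma$ containing its cone points. The cone angle at $p\in\Sigma$ is $2\pi d_p$ with $d_p\geq 1$, and we put $Y^\circ=Y\smallsetminus\Sigma$. Cohomology has real coefficients unless we say otherwise. The period coordinates of $Y$ are the classes $x_Y,y_Y\in H^1(Y,\Sigma)$ of $dx$ and $dy$. They span the \emph{tautological plane}. We use the identification $H^1(Y,\Sigma)=H^1_c(Y^\circ)$. Thus every surface near $Y$ is obtained by adding to $dx$ and $dy$ small closed forms with compact support in $Y^\circ$. Write
\[
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\bar u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}.
\]
We use the same letters for the lifts of these one-parameter groups to $\tG$. Let $\kappa\in\tG$ be the rotation through $\pi$, which generates the center.

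We will use the Mautner phenomenon \cite{Mo} in the following form. If $\tG$ acts preserving a probability measure, then any measurable function invariant under $U$ or under $\{g_t\}$ is $\tG$-invariant.

\subsection{Framed surfaces}\label{subsec: framed}
A \emph{prong} is the germ of a horizontal ray issuing from a point of $\Sigma$, pointing left or right. A \emph{framing} is a labeling of the prongs. Framed surfaces form a manifold $\Hf$ which is a finite cover of the stratum, and $\tG$ acts on it; see \cite[\S3]{BSW}.

A \emph{lattice surface} is one whose stabilizer in $G$, taking $\Sigma$ into account, is a lattice. Its orbit in $\Hf$ is a closed embedded submanifold $C=\tG/\Gamma$, where $\Gamma$ is a lattice in $\tG$. There are countably many such orbits with a given area. By Veech \cite{Ve}, a surface $Y\in C$ has a horizontal saddle connection exactly when its $U$-orbit is periodic. If it has none, then its horizontal flow is uniquely ergodic, and $g_{-t}Y$ returns to a compact set at arbitrarily large times. Haar measure is the only $U$-invariant probability measure on $C$ which gives zero mass to the set of periodic points \cite{Da}, and every nonperiodic point is generic for it \cite{DS,R2}.

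\subsection{The displacement bundle}\label{subsec: bundle}
Let $R\subset Y^\circ$ be a union of short disjoint open segments representing the prongs, and put
\[
E(Y)=H^1(Y^\circ,R).
\]
A class in $E(Y)$ can be evaluated on closed curves and on paths joining prongs. A \emph{corner arc} is a short arc joining two consecutive prongs at a point of $\Sigma$. Extending paths along the prongs to $\Sigma$ identifies $H^1(Y,\Sigma)$ with the subspace of $E(Y)$ which vanishes on the corner arcs. The \emph{residue} $\res_p(e)$ of $e\in E(Y)$ is its value on a small positive loop around $p$. The residues of a class add up to zero.

A real function on the set of prongs has a coboundary in $E(Y)$. These coboundaries are the \emph{sliding classes}, and they form a subspace $S(Y)$. The functions which are constant around each point of $\Sigma$ give real Rel. The classes with zero residues, taken modulo $S(Y)$, form $H^1(Y)$.

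The pairs $(Y^\circ,R)$ form a locally trivial family over $\Hf$. So $E$ is a flat bundle, and $\tG$ acts on it by parallel transport along orbits. The values of a class on the corner arcs are preserved. For $u_s$ and $g_t$, parallel transport is induced by the affine maps $Y\to u_sY$ and $Y\to g_tY$, since these preserve the prongs.

The cup product on $Y^\circ$ gives a flat pairing $\langle e,c\rangle$ between $e\in E(Y)$ and $c\in H^1_c(Y^\circ)$. It extends the intersection form, and $\langle x_Y,y_Y\rangle=\area(Y)$.

\begin{dfn}
The \emph{displacement bundle} $D$ has fibers
\[
D(Y)=\{e\in E(Y):\ \langle e,x_Y\rangle=\langle e,y_Y\rangle=0\}.
\]
\end{dfn}

The tautological plane is parallel along orbits, so $\tG$ preserves $D$. Let $D_0\subset D$ be the subbundle of classes with zero residues. In the invariant filtration
\begin{equation}\label{eq: filtration}
S\subset D_0\subset D,
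\end{equation}
the bundle $S$ is trivial as a flat bundle, and $D/D_0$ embeds in a trivial flat bundle. The quotient $V=D_0/S$ is the symplectic complement of the tautological plane in $H^1(Y)$. By Forni \cite[Corollary 2.2]{Fo}, for any ergodic $g_t$-invariant probability measure, the Lyapunov exponents of $g_t$ on $V$ are strictly less than $1$.

\begin{lem}\label{lem: center}
Let $n>0$ be divisible by every $d_p$. Then $\kappa^{2n}$ fixes $Y\in\Hf$. If $e\in E(Y)$ has a bounded orbit under $\kappa^{2n}$, then all residues of $e$ vanish.
\end{lem}

\begin{proof}
As $Y$ is rotated through the angle $2\pi n$, each prong at $p$ makes $n/d_p$ full turns around $p$ and returns to its place. Let $\sigma$ be a path from a prong at $p$ to a prong at $p'$. Its ends are dragged along with the prongs, so each application of $\kappa^{2n}$ changes $e(\sigma)$ by the same amount
\[
\pm n\left(\frac{\res_{p'}(e)}{d_{p'}}-\frac{\res_p(e)}{d_p}\right).
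\]
If the orbit is bounded then $\res_p(e)/d_p$ is independent of $p$. Since the residues add up to zero, they all vanish.
\end{proof}

\section{Minimal components and their models}\label{sec: models}

\subsection{Models}
Let $\Xi(M)$ be the union of $\Sigma$ and the horizontal saddle connections of $M$. Each component of $M\smallsetminus\Xi(M)$ is an open cylinder or a \emph{minimal component}. In a minimal component $N$, every horizontal half-leaf either ends at a point of $\Sigma$ or is dense in $N$; see \cite{MT}. The metric completion of $N$ is a compact surface with horizontal boundary, where a boundary circle may be reduced to a point. Each boundary circle carries a prong lying in $N$, since otherwise the nearby leaves would be closed.

Define $E(N)$ as in \S\ref{subsec: bundle}, using the prongs which lie in $N$. Integrating $dx$ over paths extended to the endpoints of the prongs gives a class $x_N\in E(N)$. If $Y$ has no horizontal saddle connection then $Y^\circ$ is a minimal component and $x_{Y^\circ}=x_Y$.

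\begin{dfn}
A \emph{model} of $N$ is a translation surface $Y$ together with an orientation preserving diffeomorphism $c:N\to Y^\circ$ such that $c^*dy=dy$.
\end{dfn}

Such a map takes oriented leaves to oriented leaves. The half-leaves ending in $\Sigma$ are those which leave every compact subset. Hence $Y$ has no horizontal saddle connection, and $c$ matches the prongs of $N$ with those of $Y$. We use $c$ to identify $E(N)$ with $E(Y)$, and to frame $Y$ when $M$ is framed. The \emph{displacement} is
\[
a=x_N-x_Y\in E(Y).
\]
Its value on a corner arc is the signed length of the boundary arc of $N$ between the two prongs. Its residues are, up to sign, the holonomies of the boundary circles of $N$. We say that the model is \emph{normalized} if $a\in D(Y)$.

\begin{lem}\label{lem: normalize}
For any model, $\langle x_N,y_Y\rangle=\area(N)$. There is a unique matrix $\left(\begin{smallmatrix}\lambda&s\\0&1\end{smallmatrix}\right)$ with $\lambda>0$ which takes $Y$ to a normalized model. If $Y$ is a normalized model of $N$ with displacement $a$, then $u_sY$ is a normalized model of $u_sN$ with displacement $u_sa$.
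\end{lem}

\begin{proof}
Represent $y_Y$ by the compactly supported form $dy-df$, where $f$ agrees near each $p\in\Sigma$ with the primitive of $dy$ vanishing at $p$. Near a boundary circle of $N$, the function $f\circ c$ is a primitive of $dy$ which vanishes on the prongs, so it tends to zero at that circle. By Stokes' theorem,
\[
\langle x_N,y_Y\rangle=\int_Ndx\wedge\big(dy-d(f\circ c)\big)=\area(N).
\]
The matrix replaces $x_Y$ by $\lambda x_Y+sy_Y$ and does not change $dy$. The new model is normalized exactly when $\lambda\area(Y)=\area(N)$ and $\lambda\langle x_N,x_Y\rangle+s\area(N)=0$. Finally, $u_s$ adds $sy_Y$ to both $x_N$ and $x_Y$, so their difference is parallel.
\end{proof}

\begin{lem}\label{lem: slide}
Let $h:N\to N'$ be an orientation preserving diffeomorphism between minimal components, with $h^*dy=dy$ and $h^*x_{N'}=x_N$. Then there is a translation equivalence $N\to N'$ which is homotopic to $h$ along the leaves.
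\end{lem}

\begin{proof}
The forms $h^*dx$ and $dx$ have the same integrals over closed curves, so $h^*dx-dx=df$ for a smooth function $f$. They also have the same integrals over paths joining the endpoints of prongs. So we may choose $f$ to tend to zero at the endpoint of every prong. Let $h'(z)$ be the point obtained by moving $h(z)$ horizontally by $-f(z)$.

On a separatrix, use the signed distance $t$ from its endpoint as a coordinate. There $h$ is the map $t\mapsto t+f(t)$, so $h'$ is defined and is the map $t\mapsto t$. Every other leaf is a complete line, as is its image under $h$, and $h'$ maps one isometrically onto the other. Hence $h'$ is a smooth bijection, with $h'^*dx=h^*dx-df=dx$ and $h'^*dy=dy$.
\end{proof}

For closed surfaces, Lemma \ref{lem: slide} is part of the description by Minsky and Weiss \cite{MW} of all surfaces with a given horizontal foliation.

\begin{lem}\label{lem: unique}
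A minimal component of a framed surface has at most one normalized model which is a lattice surface, in the sense that any two such models give the same point $(Y,a)$ of $D$.
\end{lem}

\begin{proof}
Let $(Y,c)$ and $(Y',c')$ be two such models. They have the same area and lie in the same stratum. Put $h=c'\circ c^{-1}$ and $w=h^*x_{Y'}-x_Y$. Then $w$ vanishes on the corner arcs, so $w\in H^1(Y,\Sigma)$. Also $\langle w,y_Y\rangle=0$.

Choose $t_n\to\infty$ so that $Y_n=g_{-t_n}Y$ converges. We claim that $e^{-t_n}w\to0$ in period coordinates at $Y_n$. Let $\gamma_n$ be a saddle connection of bounded length on $Y_n$. On $Y$ its horizontal component is $O(e^{t_n})$ and its vertical component is $O(e^{-t_n})$. The measures $e^{-t_n}|dx|$ on $\gamma_n$ have bounded mass. For $\varphi\in C_c^\infty(Y^\circ)$ we have $\int_{\gamma_n}d\varphi=0$, so any weak limit of these measures on $Y^\circ$ annihilates $\partial_x\varphi$. The limit is therefore invariant under the horizontal flow, and by unique ergodicity it is a multiple of area. Representing $w$ by a compactly supported form, we see that any limit of $e^{-t_n}w(\gamma_n)$ is a multiple of $\langle w,y_Y\rangle=0$. Applying this to the edges of a triangulation proves the claim.

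For large $n$ we can now add to $dx$ on $Y_n$ a small closed form in the class $e^{-t_n}w$. By Lemma \ref{lem: slide} the resulting surface is $g_{-t_n}Y'$. The union of the orbits of $Y$ and $Y'$ is a closed embedded submanifold of $\Hf$. Near $\lim Y_n$, all surfaces in this submanifold have the same tautological plane. So $w$ lies in the tautological plane of $Y$, and $\langle w,y_Y\rangle=0$ gives $w=sy_Y$ for some $s$. Since both models are normalized, $s=0$. Now apply Lemma \ref{lem: slide} to $h$.
\end{proof}

\subsection{Coordinates for surfaces of Veech type}\label{subsec: coordinates}
The \emph{diagram} $\tau$ of a framed surface $M$ consists of the following data: the graph $\Xi(M)$ with its edge lengths; the cyclic order of the labeled prongs at each vertex; and, for each component of $M\smallsetminus\Xi(M)$, its topological type, its area and the circuits along which it is attached. This is a version of the horizontal data diagram of \cite[\S5]{BSW}. It is a $U$-invariant Borel function of $M$.

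Fix a diagram $\tau$ with minimal components $N_1,\dots,N_k$ and with $l$ cylinders. Choosing a corner on each boundary circle of each cylinder defines twist parameters, which form a point of a torus $\T^l$. The group $U$ acts on them by a linear flow.

Fix also closed orbits $\cC=(C_1,\dots,C_k)$ of framed surfaces. Let $\HH_{\tau,\cC}$ be the set of framed surfaces with diagram $\tau$ such that each $N_i$ has a normalized model $Y_i\in C_i$. By Lemma \ref{lem: unique}, the twists, models and displacements define a map
\[
\Theta:\HH_{\tau,\cC}\longrightarrow\T^l\times\prod_{i=1}^kD|_{C_i}.
\]
Let $Z$ be the set of points of the target at which no $Y_i$ has a horizontal saddle connection and each $a_i$ takes the values prescribed by $\tau$ on the corner arcs. It is a $U$-invariant Borel set containing the image of $\Theta$.

\begin{prop}\label{prop: coordinates}
The map $\Theta$ is injective and $U$-equivariant. Its image is relatively open in $Z$, and $\Theta^{-1}$ is continuous. In particular $\HH_{\tau,\cC}$ and $\Theta$ are Borel.
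\end{prop}

\begin{proof}
Equivariance follows from Lemma \ref{lem: normalize}. Suppose $\Theta(M)=\Theta(M')$. Lemma \ref{lem: slide} gives translation equivalences $N_i\to N_i'$ which respect the labels of the prongs, and they extend to the metric completions. Each boundary circle carries a prong, and $\tau$ determines the edges which follow that prong along the circle. So these equivalences respect the attaching maps. The cylinders have the same twists, and hence $M=M'$.

Now fix $M$, with models $(Y_i,c_i)$ and displacements $a_i$, and take a point of $Z$ near $\Theta(M)$ with coordinates $(Y_i',a_i')$. The surface $Y_i'$ is obtained by adding small closed forms $\alpha_i,\beta_i$, compactly supported in $Y_i^\circ$, to $dx$ and $dy$. The class $a_i'-a_i$ vanishes on the corner arcs, so it is represented by another such form $\alpha_i'$. We choose all these forms to depend linearly on their classes. On $N_i$, replace $(dx,dy)$ by
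\begin{equation}\label{eq: deform}
\big(dx+c_i^*(\alpha_i+\alpha_i'),\ dy+c_i^*\beta_i\big),
\end{equation}
and give the cylinders the new twists. This yields a surface $M'$ near $M$, depending continuously on the given point. Since $Y_i'$ has no horizontal saddle connection, $N_i$ is a minimal component of $M'$. It has the model $(Y_i',c_i)$ with displacement $a_i'$. By Lemma \ref{lem: normalize} its area is unchanged, so $M'$ has diagram $\tau$, and $\Theta(M')$ is the given point.

The last assertion follows from the Lusin--Souslin theorem.
\end{proof}

\section{Construction of $U$-invariant ergodic measures}\label{sec: construction}

\subsection{Bounded displacements}\label{subsec: bounded}
Let $C=\tG/\Gamma$ be the closed orbit of a framed surface $Y$. The group $\Gamma$ acts on $D(Y)$ by a representation $\rho$, and $D|_C$ is the quotient of $\tG\times D(Y)$ by the relation $(h,v)\sim(h\gamma,\rho(\gamma)^{-1}v)$. Let $B\subset D(Y)$ be the subspace of vectors with bounded $\Gamma$-orbit. The closure $K$ of the image of $\Gamma$ in $\GL(B)$ is compact, and $\Gamma$ embeds diagonally in $\tG\times K$ as a lattice. For $b\in B$ we have a $\tG$-equivariant map
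\[
\psi_b:(\tG\times K)/\Gamma\longrightarrow D|_C,\qquad (h,o)\Gamma\longmapsto[h,o^{-1}b].
\]

By Lemma \ref{lem: center}, $S(Y)\subset B\subset D_0(Y)$. So $B/S(Y)$ embeds in the subspace of $H^1(Y)$ on which the monodromy is bounded, which is the \emph{Forni subspace} of $C$.

Given $\tau$ and $\cC$, choose bounded displacements $b_i$ with the values prescribed by $\tau$ on the corner arcs. Let $X$ be as in Theorem \ref{thm: classification}, and let $\psi$ be the product of the identity of $\T^l$ and the maps $\psi_{b_i}$. The space $X$ is a quotient of a Lie group by a lattice, and $U$ acts on it through an Ad-unipotent one-parameter subgroup. Put
\[
X'=\psi^{-1}\big(\Theta(\HH_{\tau,\cC})\big),\qquad \Psi=\Theta^{-1}\circ\psi:X'\to\HH_{\tau,\cC}.
\]
The map $\Psi$ is continuous and $U$-equivariant. We also write $\Psi$ for its composition with the map which forgets the framing.

\begin{prop}\label{prop: construct}
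Let $\lambda$ be a $U$-invariant ergodic probability measure on $X$ which projects to Haar measure on each $C_i$, and suppose $\supp\lambda$ meets $X'$. Then $\lambda(X')=1$, and $\Psi_*\lambda$ is a $U$-invariant ergodic measure of Veech type.
\end{prop}

\begin{proof}
The values on corner arcs are preserved by $\tG$, hence by $\Gamma_i$ and $K_i$. So $\lambda(\psi^{-1}Z)=1$. By Proposition \ref{prop: coordinates}, $X'$ is relatively open in $\psi^{-1}Z$. Since it meets $\supp\lambda$, it has positive measure. Since it is $U$-invariant, it has full measure.
\end{proof}

\subsection{Cyclic covers}
Let $m$ be a power of two, $n=8m$ and $\zeta=e^{2\pi i/n}$. For distinct $z_1,\dots,z_4\in\C$, consider the compact Riemann surface and one-form
\[
Y:\ w^n=(z-z_1)(z-z_2)(z-z_3)(z-z_4)^{n-3},\qquad
\omega=\frac{(z-z_4)^{n/2-2}\,dz}{w^{n/2}}.
\]
The map $z$ is totally ramified over each $z_i$ and unramified elsewhere. The form $\omega$ has a zero of order $4m-1$ at each of the four ramification points, and these make up $\Sigma$. Its square is the pullback of $dz^2/\prod(z-z_i)$, so $Y$ covers a pillowcase, with branching only at the corners. We rescale $\omega$ to have area one. The deck transformation $T(z,w)=(z,\zeta w)$ satisfies $T^*\omega=-\omega$.

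The orientation preserving affine maps of the pillowcase which fix each corner form the level two congruence subgroup of $\mathrm{PSL}_2(\Z)$. They act trivially on the homology of the four times punctured sphere, so they lift to affine automorphisms of $Y$ commuting with $T$. Thus $Y$ is a lattice surface, and the group $\Lambda$ of all these lifts has finite index in its affine group.

Let $J$ be the set of odd integers $j$ with $0<j<n/4$; it has $m$ elements. For $j\in J$ let $H_j$ be the $\zeta^j$-eigenspace of $T^*$ on $H^1(Y,\Sigma;\C)$. Since $T$ fixes each point of $\Sigma$, this is also the $\zeta^j$-eigenspace in $H^1(Y;\C)$ and in $H^1(Y^\circ;\C)$. It is the first cohomology of a nontrivial rank one local system on a four times punctured sphere, so $\dim H_j=2$.

\begin{lem}\label{lem: monodromy}
The Hermitian intersection form is definite on each $H_j$. The closure of the image of $\Lambda$ in $\prod_{j\in J}\mathrm{U}(H_j)$ contains $\prod_{j\in J}\SU(H_j)$.
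\end{lem}

\begin{proof}
Consider the form $\eta_j=(z-z_4)^{n-j-3}\,dz/w^{n-j}$. It has order $j-1$ over $z_1,z_2,z_3$, order $n-1-3j$ over $z_4$, and order $1$ at each point over $\infty$. So $\eta_j$ and $z\eta_j$ are holomorphic. They have eigenvalue $\zeta^j$, and hence span $H_j$. This proves the first assertion.

The matrices $A=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$, $A'=\left(\begin{smallmatrix}1&0\\-2&1\end{smallmatrix}\right)$ and $AA'$ each act on the pillowcase as a left or right Dehn twist about a curve $\gamma$ separating the corners into two pairs. The monodromy of the cover around $\gamma$ is $T^{\pm2}$. The map $T^2$ rotates each component of the preimage of $\gamma$, and $\zeta^{2j}\neq1$, so the cohomology of this preimage has no $\zeta^j$-eigenspace. By Mayer--Vietoris, $H_j$ is the sum of two lines, one for each side of $\gamma$. Up to isotopy, one lift of the twist is the identity over one side and $T^{\pm2}$ over the other. Therefore each of $A$, $A'$ and $AA'$ acts in $\mathrm{PU}(H_j)\cong\SO(3)$ as a rotation through the angle $4\pi j/n\in(0,\pi)$. This rotation has order $4m$.

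A proper closed subgroup of $\SO(3)$ with an element of order $4m$ either lies in a conjugate of $\mathrm{O}(2)$, or is octahedral and $m=1$. In the first case the elements of order $4m$ have a common axis. Since $4m$ is a power of two, a product of two of them has smaller order. In the second case they are odd permutations in $S_4$, and again a product of two of them does not have order four. So $\Lambda$ has dense image in each $\mathrm{PU}(H_j)$.

Automorphisms of $\SO(3)$ preserve rotation angles, and the angles $4\pi j/n$ are distinct. By Goursat's lemma for simple groups, $\Lambda$ has dense image in $\prod\mathrm{PU}(H_j)$. Taking commutators gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: nonlinear}]
Let $P$ be the tautological plane of $Y$. Let $F_1,\dots,F_m$ be the spaces $\{\eta+\bar\eta:\eta\in H_j\}$ for $j\in J$, with the Euclidean norms coming from $H_j$. The eigenvalues of $T^*$ on these $m+1$ spaces are $-1$ and $\zeta^{\pm j}$. So their sum is direct, and each $F_i$ is symplectically orthogonal to $P$. In particular $F_i\subset D(Y)$.

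Frame $Y$ and let $C=\tG/\Gamma$ be its orbit. The group $\Gamma$ acts on $H^1(Y,\Sigma)$ through a finite index subgroup of the affine group. Take $b=v_1+\dots+v_m$ with $v_i\in F_i$ and $|v_i|=r_i$. Passing to a finite index subgroup does not change the identity component of the closure of a linear group. By Lemma \ref{lem: monodromy}, $b$ is therefore bounded, and $Kb$ is a finite union of images under affine automorphisms of the product of spheres $\{|v_i|=r_i\}$.

Let $\tau$ be the diagram with no saddle connections, so that $X=(\tG\times K)/\Gamma$, and let $\lambda$ be Haar measure on $X$. Since $\Gamma$ is dense in $K$, the group $\tG$ acts ergodically on $X$, and hence so does $U$. We check that $X'$ is not empty. Choose $h\in\tG$ so that $hY$ has no horizontal saddle connection. For large $t$ we may add to $dx$ on $hY$ a small closed form in the class $e^{-t}hb$. Applying $g_t$ gives a surface with model $g_thY$ and displacement $g_thb$. So Proposition \ref{prop: construct} applies, and $\mu=\Psi_*\lambda$ is $U$-invariant and ergodic.

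By \eqref{eq: deform}, $\Theta^{-1}$ is given locally, in period coordinates, by $(Y',a)\mapsto(x_{Y'}+a,y_{Y'})$. So $\mu$ is a countable sum of measures, each absolutely continuous on the manifold $Q$ of \eqref{eq: quadric} for a suitable marking.

The manifold $Q\cong G\times(S^3)^m$ is connected and real analytic, of dimension $3+3m$. Let $L$ be an affine subspace whose intersection with a period chart has positive $\mu$-measure. Then for some marking $L$ meets $Q$ in a set of positive volume, so it contains $Q$. It therefore contains the affine hull of $Q$, which is a linear space of dimension $4+4m$. The area one locus of $L$ is then a manifold of dimension at least $3+4m$, on which countably many copies of $Q$ have volume zero. Hence $\mu$ is singular with respect to every linear measure.
\end{proof}

\section{$U$-invariant sections of vector bundles}\label{sec: sections}

In this section $\nu$ is a $\tG$-invariant ergodic probability measure on $\Hf$, and $W$ is a complex vector bundle over $\Hf$ on which $\tG$ acts continuously and linearly. Points of $\Hf$ are denoted by $q$. Both $U$ and $\{g_t\}$ are ergodic for $\nu$.

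Let $\cS$ be the space of $U$-invariant measurable sections of $W$, modulo null sets. It is finite dimensional. Indeed, suppose $\Phi_1,\dots,\Phi_j\in\cS$ are linearly independent at almost every point. The set where a further $\Phi\in\cS$ lies in their span is $U$-invariant, and so are the coefficients of $\Phi$ on that set. So either $\Phi$ is a combination of the $\Phi_i$ with constant coefficients, or it is independent of them almost everywhere. Thus $\dim\cS$ is at most the rank of $W$.

Since $g_t$ normalizes $U$, the formula $(T_t\Phi)(q)=g_t\Phi(g_{-t}q)$ defines a one-parameter group of linear maps of $\cS$. It is continuous for convergence in measure, so $T_t=e^{tL}$ for a linear map $L$.

\begin{prop}\label{prop: sections}
\begin{enumerate}
\item[(i)] Suppose $\Phi\in\cS$ is nonzero and $L\Phi=\delta\Phi$. Then $\delta$ is a nonnegative integer, and $\kappa\Phi(\kappa^{-1}q)=(-1)^\delta\Phi(q)$ almost everywhere.
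\item[(ii)] Every section in the generalized kernel of $L$ is $\tG$-invariant.
\end{enumerate}
\end{prop}

\begin{proof}
A map which is equivariant almost everywhere for each element of a group agrees almost everywhere with one which is strictly equivariant on an invariant conull set \cite[Proposition B.5]{Zi}. We always choose such representatives, extended by zero, for $U$-invariance and for the relations involving $T_t$ below.

\emph{Step 1: sections as functions on the plane.}
The space $\Omega=\tG/U$ is the universal cover of $\R^2\smallsetminus\{0\}$, with base point $e$ over $(1,0)$. Let $\Omega_0$ be the lift of the half-plane $\{v_1>0\}$ which contains $e$, with coordinates $(v_1,v_2)$. Up to a null set, $\Omega$ is the disjoint union of the sets $\kappa^j\Omega_0$ for $j\in\Z$, and consecutive ones share a boundary ray.

For $\Phi\in\cS$ define $\Phi_q:\Omega\to W_q$ by $\Phi_q(hU)=h\Phi(h^{-1}q)$. Then
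\begin{equation}\label{eq: rules}
\Phi_q(hv)=h\,\Phi_{h^{-1}q}(v),\qquad \Phi_q(e^tv)=(T_t\Phi)_q(v).
\end{equation}
Let $L^0$ be the space of measurable functions on $\Omega$, with local convergence in measure. It is a Polish vector space on which $\tG$ acts continuously. Let $\cV_q\subset L^0$ be spanned by the constants and the functions $\ell\circ\Phi_q$, where $\ell\in W_q^*$ and $\Phi$ runs over a basis of $\cS$. By \eqref{eq: rules},
\begin{equation}\label{eq: equivariant}
\cV_q\circ h=\cV_{h^{-1}q}.
\end{equation}
So $\cV_q$ has constant finite dimension almost everywhere.

Choose a measurable basis of $\cV_q$. By Lusin's theorem there are compact sets $\cK$, of measure arbitrarily close to one, on which this basis is continuous and such that $\cK=\supp(\nu|_\cK)$. They have the following property.
\begin{itemize}
\item[($*$)] If $q_n\to q'$ in $\cK$ and $\varphi_n\in\cV_{q_n}$ converges to $\varphi$ in $L^0$, then $\varphi\in\cV_{q'}$, and the coordinates of $\varphi_n$ converge to those of $\varphi$.
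\end{itemize}
Indeed, if the coordinates were unbounded, dividing by the largest one and passing to a limit would give a linear relation among the basis vectors at $q'$.

\emph{Step 2: rescaled limits are smooth.}
We claim that for almost every $q$, if $f_t\in\cV_q$ and $f_t\circ g_t\to\varphi$ in $L^0$ as $t\to+\infty$, then $\varphi$ agrees almost everywhere with a smooth function.

Fix a sequence of sets $\cK$ as above with measures tending to one. By ergodicity, for almost every $q$, each point of each $\cK$ is a limit of points $g_{-t}q\in\cK$ with $t\to+\infty$. Since $f_t\circ g_t\in\cV_{g_{-t}q}$, property ($*$) gives $\varphi\in\cV_{q'}$ for almost every $q'$. By Fubini's theorem and \eqref{eq: equivariant}, there is a point $q'$ such that $\varphi\circ h\in\cV_{q'}$ for almost every $h$, and then by continuity for every $h$.

So the translates of $\varphi$ span a finite dimensional continuous representation $\pi$ of $\tG$. For a basis $\varphi_i$ of it we have $\varphi_i(hv)=\sum_j\pi_{ij}(h)\varphi_j(v)$ for almost every $(h,v)$. The functions $\pi_{ij}$ are smooth, so fixing a typical $v$ proves the claim.

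\emph{Step 3: proof of (i).}
By \eqref{eq: rules}, $\Phi_q$ is homogeneous of degree $\delta$. Hence
\[
e^{-\delta t}\,\Phi_q\big(g_t\kappa^j(v_1,v_2)\big)=v_1^\delta\,\Phi_q\big(\kappa^j(1,e^{-2t}v_2/v_1)\big).
\]
Note that $(1,s)=\bar u_se$. By the Lebesgue density theorem along the orbits of $\bar u_s$, for almost every $q$ and every $j$ the function $s\mapsto\Phi_q(\kappa^j(1,s))$ is approximately continuous at $0$. So for $\ell\in W_q^*$, the functions $e^{-\delta t}\,\ell\circ\Phi_q\circ g_t$ converge in $L^0$ to the function
\begin{equation}\label{eq: limit}
\varphi\big(\kappa^j(v_1,v_2)\big)=c_jv_1^\delta,\qquad c_j=\ell\big(\Phi_q(\kappa^je)\big).
\end{equation}
By Step 2, $\varphi$ is smooth. Along a segment crossing the common boundary of $\kappa^j\Omega_0$ and $\kappa^{j+1}\Omega_0$, it equals $c_js^\delta$ for $s>0$ and $c_{j+1}|s|^\delta$ for $s<0$. By ergodicity $\Phi(q)\neq0$ almost everywhere, so we can choose $\ell$ with $c_0\neq0$. Smoothness then forces $\delta$ to be a nonnegative integer. It also forces $c_{j+1}=(-1)^\delta c_j$ for every $\ell$ and $j$. For $j=0$ this is the formula in (i).

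\emph{Step 4: the kernel of $L$.}
Let $\cV'_q$ be defined like $\cV_q$, using only sections in $\ker L$. By Step 3 with $\delta=0$, for almost every $q$ and every $f\in\cV_q'$, the function $f\circ g_t$ converges to a constant as $t\to+\infty$. The same holds as $t\to-\infty$. Indeed, if $r$ is the rotation through $\pi/2$, then $f\circ g_{-t}=(f\circ r)\circ g_t\circ r^{-1}$ and $f\circ r\in\cV'_{r^{-1}q}$.

Choose a measurable basis of $\cV_q'$ containing the constant function $1$. By the theorems of Lusin and Egorov, there is a compact set $\cK'$ of positive measure on which this basis is continuous, and on which both convergences are uniform for the basis vectors. By Poincar\'e recurrence there are $q_n\in\cK'$ and $t_n\to\infty$ with $q_n'=g_{-t_n}q_n\in\cK'$. We may assume that $q_n$ and $q_n'$ converge. Composition with $g_{t_n}$ is an isomorphism
\[
\cV'_{q_n}/\C\longrightarrow\cV'_{q_n'}/\C,
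\]
and its inverse is composition with $g_{-t_n}$. By uniform convergence and the analogue of ($*$), the matrices of both maps tend to zero. This is possible only if $\cV'_q=\C$.

So for $\Phi\in\ker L$ and almost every $q$, the function $\Phi_q$ is essentially constant. By \eqref{eq: rules} its essential value is a $\tG$-invariant section. By Fubini's theorem this section equals $\Phi$ almost everywhere.

\emph{Step 5: there are no Jordan blocks at $0$.}
Suppose $L\Phi'=\Phi\neq0$ and $L\Phi=0$, so that $T_t\Phi'=\Phi'+t\Phi$. By Step 4, $\Phi_q$ is the constant $\Phi(q)$. As in Step 3, $\Phi'_q\circ g_t-t\Phi(q)$ converges in measure to the function
\[
\kappa^j(v_1,v_2)\longmapsto\Phi'_q(\kappa^je)+(\log v_1)\,\Phi(q).
\]
This function is not locally bounded, contrary to Step 2. So the generalized kernel of $L$ equals its kernel, and (ii) follows from Step 4.
\end{proof}

\section{Classification of ergodic measures}\label{sec: classification}

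To apply Proposition \ref{prop: sections} to measures, we need a substitute for the covariance which requires no moments.

\begin{lem}\label{lem: covariance}
Let $D'$ be a finite dimensional real vector space. There is a $\GL(D')$-equivariant Borel map which assigns to each probability measure $\theta$ on $D'$ a positive semidefinite tensor in $\Sym^2D'$ whose range is the linear span of $\supp\theta$.
\end{lem}

\begin{proof}
Let $I$ be this span; if $I=0$ we take the zero tensor. On $I^*\smallsetminus\{0\}$ the function $\ell\mapsto\theta\{\ell\neq0\}$ is positive, lower semicontinuous and invariant under scaling. So its infimum $\varepsilon$ is positive. The set
\[
\Big\{\ell\in I^*:\ \int\min(1,|\ell|)\,d\theta<\varepsilon/2\Big\}
\]
is an open neighborhood of $0$, and it is bounded by Fatou's lemma. The average of $\ell\otimes\ell$ over this set, with respect to Lebesgue measure, is an inner product on $I$. We take the dual tensor in $\Sym^2I\subset\Sym^2D'$.
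\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rigidity}]
The conditional measures $\theta_q$ on the fibers of $D$ are $U$-equivariant. Lemma \ref{lem: covariance} turns them into a $U$-invariant positive semidefinite section $\Phi$ of $\Sym^2D$. We apply Proposition \ref{prop: sections} to the complexification of this bundle. By part (i),
\[
T_t\Phi=\sum_{\delta,j}e^{\delta t}t^j\,\Phi_{\delta,j},
\]
where the sum is finite and the exponents $\delta$ are nonnegative integers.

Suppose a positive exponent occurs. Let $\Phi'=\Phi_{\delta,j}\neq0$ be the coefficient of the fastest growing term. Then $L\Phi'=\delta\Phi'$, and $\Phi'=\lim e^{-\delta t}t^{-j}T_t\Phi$ is positive semidefinite. The tensor $\kappa\Phi'(\kappa^{-1}q)=(-1)^\delta\Phi'(q)$ is positive semidefinite as well. So $\delta$ is even, and $\delta\geq2$. We have
\begin{equation}\label{eq: growth}
g_t\Phi'(q)=e^{\delta t}\,\Phi'(g_tq).
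\end{equation}

On each of the bundles $D/D_0$, $V$ and $S$ from \eqref{eq: filtration}, the norm of $g_t$ is $o(e^t)$ almost everywhere. By Poincar\'e recurrence, a section of the symmetric square of one of these bundles which satisfies \eqref{eq: growth} must vanish. So the image of $\Phi'$ in $\Sym^2(D/D_0)$ is zero. Since $\Phi'$ is semidefinite, it lies in $\Sym^2D_0$. In the same way it lies in $\Sym^2S$, and then it is zero. This is a contradiction.

So $\Phi$ lies in the generalized kernel of $L$, and by part (ii) it is $\tG$-invariant. Its range is an invariant subbundle $I$ which carries $\theta$, and $\Phi$ defines an invariant metric on $I$.

Let $d$ be the rank of $I$. The bundle of orthonormal frames of $I$ has a $\tG$-invariant probability measure, given by $\nu$ on the base and Haar measure on the fibers. Writing $\theta_q$ in the coordinates of a frame gives a $U$-invariant map from this bundle to the probability measures on $\R^d$. By the Mautner phenomenon this map is $\tG$-invariant. Hence so is $\theta$.
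\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: classification}]
Lift $\mu$ to an ergodic measure on $\Hf$, still denoted by $\mu$. The diagram is almost everywhere equal to some $\tau$. There are countably many choices of $\cC$, and the sets $\HH_{\tau,\cC}$ are $U$-invariant and Borel. So one of them has full measure.

Let $\theta_i$ be the projection of $\Theta_*\mu$ to $D|_{C_i}$. Models have no horizontal saddle connections, so the projection of $\theta_i$ to $C_i$ gives zero mass to the periodic points. By \S\ref{subsec: framed} it is Haar measure. Theorem \ref{thm: rigidity} now shows that $\theta_i$ is $\tG$-invariant and is carried by an invariant subbundle with an invariant metric.

Since $\tG$ acts transitively on $C_i$, this subbundle comes from a $\Gamma_i$-invariant subspace of the fiber with an invariant inner product. Such a subspace consists of bounded displacements. Likewise $\theta_i$ comes from an ergodic $\Gamma_i$-invariant probability measure on this subspace. That measure is $K_i$-invariant, and by ergodicity it is the uniform measure on one orbit $K_ib_i$. This proves (1).

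It follows that $\Theta_*\mu$ is carried by $\psi(X)$. The map $\psi$ identifies this set with the quotient of $X$ by a compact group commuting with $U$, namely the product of the stabilizers of the $b_i$ in the $K_i$. So $\Theta_*\mu$ has a $U$-invariant lift to $X$, and almost every ergodic component $\lambda$ of the lift also projects to $\Theta_*\mu$. Ratner's theorem \cite{R1} says that an ergodic invariant probability measure of an Ad-unipotent flow is the homogeneous measure on a closed orbit of a subgroup. Thus $\lambda$ is homogeneous, and $\mu=\Psi_*\lambda$.

Bounded displacements have zero residues by Lemma \ref{lem: center}, which gives (2). For (3), recall from \S\ref{subsec: bounded} that $B/S(Y)$ embeds in the Forni subspace. All Lyapunov exponents on that subspace are zero. In genus one the exponents on $H^1(Y)$ are $\pm1$, and in genus two the remaining ones are $\pm1/3$ or $\pm1/2$ by \cite{Ba}. So the Forni subspace vanishes in these cases.
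\end{proof}

\section{Orbits with bounded displacement are generic}\label{sec: generic}

\begin{proof}[Proof of Theorem \ref{thm: generic}]
Frame $M$, and choose $\tau$, $\cC$ and the $b_i$ so that $M=\Psi(\xi)$ for some $\xi\in X'$. By Ratner's equidistribution theorem \cite{R2}, $\xi$ is generic for an ergodic homogeneous probability measure $\lambda$ on $X$, and $\xi\in\supp\lambda$. The models of $M$ are not periodic for $U$, so $\lambda$ projects to Haar measure on each $C_i$. By Proposition \ref{prop: construct}, $\lambda(X')=1$ and $\mu=\Psi_*\lambda$ is an ergodic measure of Veech type.

The averages along the orbit of $\xi$ and their limit $\lambda$ are all carried by $X'$. By the portmanteau theorem they converge weakly as probability measures on the metric space $X'$. Since $\Psi$ is continuous on $X'$, the averages along the orbit of $M$ converge to $\mu$, and $M\in\supp\mu$.
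\end{proof}

\end{document}
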